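\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}

\title{Volume growth of graphs with nonnegative entropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph has {\em nonnegative entropic curvature} if the entropy is convex
along the geodesics of a discrete transportation metric. This notion is due
to [Erbar-Maas, Arch. Ration. Mech. Anal., 2012] and [Mielke, Calc. Var.,
2013]. We prove that such graphs have polynomial growth: if the degrees are
at most $\Delta$, then every ball of radius $r\geq1$ has at most
$(Cr)^{5\Delta/4}$ vertices, where $C$ is an absolute constant. The exponent
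has the optimal order. We also prove that a vertex-transitive graph with
nonnegative entropic curvature is quasi-isometric to a Euclidean lattice,
and that a group with such a Cayley graph is virtually abelian.
\end{abstract}

\section{Introduction}

Two classical theorems describe manifolds of nonnegative Ricci curvature on
a large scale. By the Bishop-Gromov inequality, their balls grow no faster
than Euclidean balls. By the Cheeger-Gromoll splitting theorem, the
fundamental group of a compact one is virtually abelian. This paper is about
the corresponding statements for graphs. Since a graph has several Ricci
curvatures, we begin by recalling them.

The curvature of Bakry and \'Emery \cite{BE} comes from Bochner's formula.
The curvature of Ollivier \cite{O09}, modified by Lin, Lu and Yau
\cite{LLY11}, compares the transportation distance between two small balls
with the distance between their centers. The third notion is the entropic
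curvature of Erbar and Maas \cite{EM} and Mielke \cite{Mi}. It is the
discrete form of the definition of Lott, Villani and Sturm, and is expressed
through the convexity of the entropy.

Ollivier \cite[Problems L and T]{O10} asked whether nonnegative curvature
gives a Bishop-Gromov type bound on graphs, and whether it excludes
expanders. He attributed the second question to Milman and Naor. For the
first two curvatures much is now known. Salez \cite{Sa} excluded expanders
of bounded degree. Under nonnegative Bakry-\'Emery curvature, polynomial
growth was proved by Blachar, Pajot and Salez \cite{BPS} for edge-regular
graphs, and by Guo, Huang and Huang \cite{GHH}, together with volume
doubling, for all graphs of bounded degree. Under nonnegative Ollivier
curvature, it was proved by Brena, Hutchcroft and M\"unch \cite{BHM} for
transitive graphs, and in \cite{Poly1,Poly2} for all graphs of bounded
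degree. By \cite{BHM} and the work of Brena and Bru\`e \cite{BB}, a group
with a Cayley graph of nonnegative Ollivier curvature is virtually abelian.

These theorems do not cover the entropic curvature. It is defined by a
global inequality, and it can differ considerably from the other two
\cite{KLMP}. When it is nonnegative, Erbar and Fathi \cite{EF} proved
gradient estimates, a Buser inequality, and lower bounds for the spectral
gap. Their estimates include the decay of total variation that drives the
non-expansion argument of \cite{Sa}. As far as we know, however, the problem
of polynomial growth has remained open for this curvature. We settle it here.

All graphs below are simple and connected, with at least two vertices. They
may be infinite, but their degrees are bounded. We write $B(o,r)$ for the
set of vertices at distance at most $r$ from $o$.

\begin{theorem}\label{t1}
Let $G$ be a graph with nonnegative entropic curvature and degrees at most
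$\Delta$. Put $C=30000$.
\begin{enumerate}
\item For every vertex $o$ and every $r\geq 1$, we have
$|B(o,r)|\leq (Cr)^{5\Delta/4}$.
\item If $G$ has $n<\infty$ vertices, then the spectral gap $\lambda_1$ of
its normalized Laplacian satisfies $\lambda_1\leq 2C^2n^{-8/(5\Delta)}$.
\end{enumerate}
\end{theorem}

By Item 2, expanders with nonnegative entropic curvature have maximum degree
at least a constant times $\log n$. This bound and both exponents have the
right order. For transitive graphs we can determine the large scale
structure.

\begin{theorem}\label{t2}
Let $G$ be a vertex-transitive graph with nonnegative entropic curvature.
Then $G$ is quasi-isometric to $\Z^k$ for some $k\geq0$. If $G$ is a Cayley
graph of a group $\Gamma$, then $\Gamma$ is virtually abelian.
\end{theorem}

Two of our steps have analogues in the study of Ricci-flat graphs by Lin, Lu and Yau
\cite{LLY}. They extract information from the curvature by choosing a test
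function around a single edge \cite[Lemma 2]{LLY}. They also add up
one-edge estimates along a long geodesic, and so show that a Cayley graph of
a lattice with geodesic lines must be flat \cite[Theorem 2]{LLY}. Here the
test object is a density carried by the two ends of an edge. Varying its two
weights bounds the relative entropy of the random walks from these ends, and
summing along geodesics then leads to Theorem \ref{t1}. In Theorem \ref{t2},
Lipschitz harmonic functions play the part of the lines. They force equality
in the curvature estimate, and we again reach a contradiction by summing
along a geodesic.

Section 2 contains the definitions and the estimates on one edge. Theorems
\ref{t1} and \ref{t2} are proved in Sections 3 and 4. Section 5 discusses
examples and gives a consequence for finite groups.

\section{Notations and Lemmas}

Let $G=(V,E)$ be a graph with degrees $d_x\leq\Delta$ and graph distance
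$d(x,y)$. The normalized Laplacian and the heat semigroup are
$$Lf(x)=\frac1{d_x}\sum_{y\sim x}\bigl(f(y)-f(x)\bigr),\qquad P_t=e^{tL}.$$
Let $m_x^t$ be the distribution at time $t$ of the continuous-time random
walk from $x$. Thus $P_tf(x)=\sum_z m^t_x(z)f(z)$, and
$d_xm_x^t(z)=d_zm_z^t(x)>0$ for $t>0$. The number of steps is a Poisson
variable, so every Lipschitz function has finite moments under $m_x^t$. We
write $\Lip(f)$ for the Lipschitz constant of $f$, and call $f$
{\em harmonic} if $Lf=0$.

The logarithmic mean of $a,b\geq 0$ is
$\theta(a,b)=\int_0^1a^{1-s}b^s\,ds$. It equals $(a-b)/(\log a-\log b)$ for
distinct positive $a$ and $b$, and it satisfies
\begin{equation}\label{eq:mean}
\sqrt{ab}\leq\theta(a,b)\leq\frac{a+b}2 .
\end{equation}
On an edge $xy$ write $\nabla\psi=\psi(y)-\psi(x)$. Define
\begin{align*}
\cA(\rho,\psi)&=\sum_{xy\in E}\theta\cdot(\nabla\psi)^2,\\
\cB(\rho,\psi)&=\sum_{xy\in E}\Bigl[\tfrac12\bigl(\partial_1\theta\cdot L\rho(x)
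+\partial_2\theta\cdot L\rho(y)\bigr)(\nabla\psi)^2
-\theta\cdot\nabla\psi\,\nabla L\psi\Bigr],
\end{align*}
where $\theta$ and its derivatives are evaluated at $(\rho(x),\rho(y))$. The
form $\cA$ is defined for $\rho\geq0$, and $\cB$ for $\rho>0$.

We say that $G$ has {\em nonnegative entropic curvature} if
\begin{equation}\label{eq:def}
\cB(\rho,\psi)\geq 0
\end{equation}
for all $\rho\colon V\to(0,\infty)$ and all finitely supported $\psi$. For a
finite graph, this is equivalent to the geodesic convexity of the entropy
\cite[Section 4]{EM}. For an infinite graph we take it as the definition.
Only finitely many terms in \eqref{eq:def} are nonzero.

The first lemma is the reverse Poincar\'e inequality of Erbar and Fathi
\cite{EF}. We include the proof in order to cover infinite graphs.

\begin{lemma}\label{l1}
Let $G$ have nonnegative entropic curvature. If $\rho\geq0$ has finite
support, $f$ is Lipschitz, and $t>0$, then
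$$2t\,\cA(\rho,P_tf)\leq\sum_x d_x\,\rho(x)\,P_t(f^2)(x).$$
\end{lemma}
{\bf Proof:}
Both sides involve only finitely many starting points. By dominated
convergence, we may therefore assume that $f$ has finite support. Put
$\rho_s=P_s\rho$ and $f_s=P_{t-s}f\in\ell^2(V)$ for $0\leq s\leq t$.

Let $\epsilon>0$. The values of $\rho_s+\epsilon$ lie in a compact
subinterval of $(0,\infty)$. Hence $\cB(\rho_s+\epsilon,\cdot)$ is a bounded
quadratic form on $\ell^2(V)$, and it is nonnegative by \eqref{eq:def}. So
$$\frac{d}{ds}\cA(\rho_s+\epsilon,f_s)=2\cB(\rho_s+\epsilon,f_s)\geq0 .$$
Letting $\epsilon\to0$ gives $\cA(\rho_s,f_s)\geq\cA(\rho,P_tf)$. By
reversibility and \eqref{eq:mean},
\begin{align*}
\frac{d}{ds}\sum_x d_x\rho_s(x)f_s(x)^2
&=\sum_x d_x\rho_s(x)\bigl(L(f_s^2)-2f_sLf_s\bigr)(x)\\
&=\sum_{xy\in E}\bigl(\rho_s(x)+\rho_s(y)\bigr)(\nabla f_s)^2\\
&\geq2\cA(\rho_s,f_s)\geq 2\cA(\rho,P_tf).
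\end{align*}
The sum being differentiated is nonnegative at $s=0$, and it equals the
right side of the lemma at $s=t$. Integrating over $s$ proves the lemma.
\hfill$\square$

\medskip
For $p,q>0$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
R(p,q):=q\log\frac qp-q+p
=\int_0^1\frac{(1-\alpha)(q-p)^2}{(1-\alpha)p+\alpha q}\,d\alpha .
\end{equation}
Let $D_t(x,y)=\sum_zR(m_x^t(z),m_y^t(z))$. This is the relative entropy of
$m_y^t$ with respect to $m_x^t$. The first estimate in the next lemma is
essentially in \cite{EF}. The second needs test densities with unequal
weights.

\begin{lemma}\label{l2}
Let $G$ have nonnegative entropic curvature. For every edge $xy$ and every
$t>0$,
\begin{align}
\|m_x^t-m_y^t\|_1&\leq\sqrt{\Delta/t},\label{eq:tv}\\
D_t(x,y)&\leq\min\Bigl\{\frac{\pi^2\Delta}{16\,t},\;3\sqrt{\Delta/t}\Bigr\}.
\label{eq:kl}
\end{align}
\end{lemma}
{\bf Proof:}
Write $p=m_x^t$ and $q=m_y^t$. For $0<\alpha<1$, define
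$$\rho(u)=\begin{cases}1-\alpha&\mbox{ if }u=x,\\ \alpha&\mbox{ if }u=y,\\
0&\mbox{ otherwise,}\end{cases}
\qquad f=\frac{q-p}{(1-\alpha)p+\alpha q}.$$
We have $-1/(1-\alpha)\leq f\leq1/\alpha$. Therefore
\begin{equation}\label{eq:S1}
S_\alpha:=\sum_z\frac{(q(z)-p(z))^2}{(1-\alpha)p(z)+\alpha q(z)}
=P_tf(y)-P_tf(x)\leq\frac1{\alpha(1-\alpha)} .
\end{equation}
Only the edge $xy$ contributes to $\cA(\rho,\cdot)$, so
$\cA(\rho,P_tf)=\theta(1-\alpha,\alpha)S_\alpha^2$. Also
$(1-\alpha)P_t(f^2)(x)+\alpha P_t(f^2)(y)=S_\alpha$. Lemma \ref{l1} now
gives
\begin{equation}\label{eq:S2}
S_\alpha\leq\frac{\Delta}{2t\,\theta(1-\alpha,\alpha)} .
\end{equation}
By the Cauchy-Schwarz inequality, $\|p-q\|_1^2\leq S_{1/2}\leq\Delta/t$.
This is \eqref{eq:tv}.

By \eqref{eq:taylor}, $D_t(x,y)=\int_0^1(1-\alpha)S_\alpha\,d\alpha$. The
symmetry of $\theta$ and the substitution $u=1-2\alpha$ give
$$\int_0^1\frac{(1-\alpha)\,d\alpha}{\theta(1-\alpha,\alpha)}
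=\int_0^1\frac1{2u}\log\frac{1+u}{1-u}\,du
=\sum_{j\geq0}\frac1{(2j+1)^2}=\frac{\pi^2}8 .$$
With \eqref{eq:S2}, this proves the first bound in \eqref{eq:kl}. For the
second, take the geometric mean of \eqref{eq:S1} and \eqref{eq:S2}, and use
\eqref{eq:mean}. We get
$$D_t(x,y)\leq\sqrt{\frac{\Delta}{2t}}\int_0^1
\alpha^{-3/4}(1-\alpha)^{1/4}\,d\alpha
\leq4\sqrt{\frac\Delta{2t}}\leq3\sqrt{\frac\Delta t}.$$
\hfill$\square$

\medskip
Let $\phi(u)=-u\log u$, and let $H_t(x)=\sum_z\phi(m_x^t(z))$ be the entropy
of the walk. We estimate $H_t$ by applying the heat operator in the starting
point $x$. This idea is known from Bamler's work on the pointed Nash entropy
of a Ricci flow \cite{Ba}.

\begin{lemma}\label{l3}
Let $G$ have nonnegative entropic curvature. For every vertex $x$ and every
$t\geq\Delta$,
$$H_t(x)\leq6\Delta+\frac{\pi^2\Delta}{16}\log\frac t\Delta .$$
\end{lemma}
{\bf Proof:}
Fix $z$. The function $u_s(x)=m_x^s(z)$ solves $\partial_su_s=Lu_s$. For
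$\epsilon>0$, a direct calculation gives
$$(\partial_s-L)\phi(u_s+\epsilon)(x)
=\frac1{d_x}\sum_{y\sim x}R\bigl(u_s(x)+\epsilon,u_s(y)+\epsilon\bigr)
=:j_{s,\epsilon}(x).$$
All these functions are bounded, so Duhamel's formula applies:
$$\phi(u_t+\epsilon)=P_t\bigl(\phi(u_0+\epsilon)\bigr)
+\int_0^tP_{t-s}j_{s,\epsilon}\,ds .$$
Let $\epsilon\downarrow0$. The first term on the right tends to $0$, since
$u_0$ takes only the values $0$ and $1$. By \eqref{eq:taylor},
$j_{s,\epsilon}$ is nonnegative and increases to $j_{s,0}$ for $s>0$. We may
thus pass to the limit and then sum over $z$. The result is
$$H_t=\int_0^tP_{t-s}J_s\,ds,\qquad\mbox{where }
J_s(x)=\frac1{d_x}\sum_{y\sim x}D_s(x,y).$$
By \eqref{eq:kl},
$$H_t(x)\leq\int_0^\Delta3\sqrt{\frac\Delta s}\,ds
+\int_\Delta^t\frac{\pi^2\Delta}{16\,s}\,ds
=6\Delta+\frac{\pi^2\Delta}{16}\log\frac t\Delta .$$
\hfill$\square$

\section{Proof of Theorem \ref{t1}}

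{\bf Proof of Theorem \ref{t1}:}
For a real number $r\geq1$, put $t=10^4\Delta r^2$. Both items follow from
one claim.

\medskip
\noindent{\bf Claim:} Let $o$ be a vertex and $n$ a positive integer.
Suppose that a probability distribution $\nu$ satisfies
$\nu(z)\leq\Delta/n$ for all $z$, and $\|m_o^t-\nu\|_1\leq1/100$. Then
$n\leq(Cr)^{5\Delta/4}$.

\medskip
We may assume $n\geq2\Delta$. Let $T=\{z: m_o^t(z)>2\Delta/n\}$. Then
$\nu(T)\leq m_o^t(T)/2$, while $m_o^t(T)-\nu(T)\leq1/200$. Hence
$m_o^t(T)\leq1/100$. Keep only the terms of $H_t(o)$ outside $T$, and apply
Lemma \ref{l3}:
$$0.99\log\frac n{2\Delta}\leq H_t(o)
\leq6\Delta+\frac{\pi^2\Delta}8\log(100r).$$
Now $\pi^2/7.92<5/4$, $\log(2\Delta)\leq2\Delta/e$, and $e^{28/5}<300$. So
$$\log n\leq7\Delta+\frac{5\Delta}4\log(100r)\leq\frac{5\Delta}4\log(Cr).$$
This proves the claim.

For Item 1, let $n=|B(o,r)|$ and $\nu=\frac1n\sum_{y\in B(o,r)}m_y^t$. Add
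up \eqref{eq:tv} along a geodesic from $o$ to $y\in B(o,r)$. We get
$\|m_o^t-m_y^t\|_1\leq r\sqrt{\Delta/t}=1/100$, and hence
$\|m_o^t-\nu\|_1\leq1/100$. By reversibility,
$$\nu(z)=\frac1n\sum_{y\in B(o,r)}\frac{d_z}{d_y}\,m_z^t(y)\leq\frac\Delta n .$$
The claim gives Item 1.

For Item 2, let $n=|V|$, and let $\nu(z)=d_z/(2|E|)\leq\Delta/n$ be the
stationary distribution. Take $r=\sqrt{2/\lambda_1}$, which is at least $1$.
Every function $g$ satisfies
$$\lambda_1\sum_{x,y\in V}\nu(x)\nu(y)\bigl(g(x)-g(y)\bigr)^2
\leq\frac1{|E|}\sum_{xy\in E}(\nabla g)^2 .$$
Apply this to $g(x)=\sqrt{m_x^t(z)}$ and sum over $z$. For any $x$ and $y$,
the Cauchy-Schwarz inequality gives
$\|m_x^t-m_y^t\|_1\leq2\|\sqrt{m_x^t}-\sqrt{m_y^t}\|_2$. On an edge,
\eqref{eq:S2} gives
$\|\sqrt{m_x^t}-\sqrt{m_y^t}\|_2^2\leq\frac12S_{1/2}\leq\Delta/(2t)$. Thus
$$\sum_{x,y\in V}\nu(x)\nu(y)\|m_x^t-m_y^t\|_1^2
\leq\frac{2\Delta}{\lambda_1t}=10^{-4}.$$
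So some vertex $o$ has $\sum_y\nu(y)\|m_o^t-m_y^t\|_1\leq1/100$. Since
$\nu=\sum_y\nu(y)m_y^t$, the claim applies. It gives
$n\leq(2C^2/\lambda_1)^{5\Delta/8}$, which is Item 2. \hfill$\square$

\section{Proof of Theorem \ref{t2}}

We use two known facts about a vertex-transitive graph $G$ of polynomial
growth.

\medskip
\noindent{\bf Theorem (Gromov \cite{Gr}, Trofimov \cite{Tr})}
{\it There are groups $K\trianglelefteq N\leq{\rm Aut}(G)$ such that $N$ has
finitely many orbits on $V$, the orbits of $K$ are finite, and $N/K$ is a
finitely generated nilpotent group acting on the set of $K$-orbits with
finite stabilizers. If $G$ is a Cayley graph of $\Gamma$, then one can take
$K$ trivial and $N$ of finite index in $\Gamma$.}

\medskip
The second fact follows from the Gaussian upper bound for the random walk.

\medskip
\noindent{\bf Theorem (see \cite{HS} and \cite[Section 14]{Wo})}
{\it There is a constant $C_0$ such that, for all $x\in V$ and $t>0$,}
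\begin{equation}\label{eq:diff}
\sum_zm_x^t(z)\,d(x,z)\leq C_0\sqrt t .
\end{equation}

\noindent{\bf Proof of Theorem \ref{t2}:}
We may assume that $G$ is infinite. Let $\Delta$ be its degree, and fix a
vertex $o$. By Theorem \ref{t1}, $G$ has polynomial growth, so both facts
apply. Put $N_1=N$ and $N_{i+1}=[N_i,N]K$. Then $N_i=K$ for large $i$. Our
goal is to show that the orbit $N_2o$ is finite.

Polynomial growth also gives a sequence of balls $W_j$ whose edge boundaries
have size $o(|W_j|)$. For every Lipschitz function $g$, the terms from edges
inside $W_j$ cancel in $\sum_{x\in W_j}Lg(x)$. Hence
\begin{equation}\label{eq:folner}
\frac1{|W_j|}\sum_{x\in W_j}Lg(x)\longrightarrow0 .
\end{equation}
From \eqref{eq:tv} we get
\begin{equation}\label{eq:lip}
\Lip(P_tf)\leq\sqrt{\Delta/t}\;\|f\|_\infty .
\end{equation}
In particular, bounded harmonic functions are constant.

We need three claims. The first is known for groups (see \cite{MPTY}).

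\medskip
\noindent{\bf Claim a:} Let $w$ be Lipschitz and harmonic. Then
$w\circ\gamma-w$ is constant for every $\gamma\in N$, and it is zero for
$\gamma\in N_2$.

\medskip
The orbits of $K$ have uniformly bounded diameter. So for $\gamma\in K$, the
function $w\circ\gamma-w$ is bounded and harmonic, hence constant. The
constant is zero because the orbit $Ko$ is finite.

Now suppose that $w$ is invariant under $N_{i+1}$, and let $\gamma\in N_i$.
Write a vertex as $x=\beta x_0$, where $\beta\in N$ and $x_0$ is one of
finitely many orbit representatives. Since $\gamma$ and $\beta$ commute
modulo $N_{i+1}$,
$$|w(\gamma x)-w(x)|=|w(\beta\gamma x_0)-w(\beta x_0)|
\leq\Lip(w)\,d(\gamma x_0,x_0).$$
So $w\circ\gamma-w$ is again a constant $\chi(\gamma)$, and
$\chi\colon N_i\to\R$ is a homomorphism. Suppose $i\geq2$, and let
$\sigma\in N_{i-1}$ and $\beta\in N$. The commutator $[\sigma^n,\beta^n]$
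equals $[\sigma,\beta]^{n^2}$ modulo $N_{i+1}$, and it moves $o$ by $O(n)$.
Thus $n^2\chi([\sigma,\beta])=O(n)$, and $\chi$ vanishes on $N_i$. Claim a
follows by downward induction on $i$.

\medskip
\noindent{\bf Claim b:} The space of Lipschitz harmonic functions vanishing
at $o$ has a finite basis $h=(h_1,\ldots,h_\ell)$ such that, for all
$v\in\R^\ell$ and all vertices $x$ and $x'$,
\begin{align}
\lim_{t\to\infty}\frac1t\sum_zm_{x'}^t(z)\,\langle v,h(z)-h(x)\rangle^2
&=|v|^2,\label{eq:var}\\
\lim_{j\to\infty}\frac{2\,\cA({\bf 1}_{W_j},\langle v,h\rangle)}{\Delta|W_j|}
&=|v|^2.\label{eq:energy}
\end{align}

Claim a assigns to each $w$ in this space a homomorphism $N/K\to\R$. If the
homomorphism is zero, then $w$ is bounded, so $w=0$. Hence the dimension
$\ell$ is finite.

Let $q_w=L(w^2)$, so that $q_w(x)=\frac1\Delta\sum_{y\sim x}(w(y)-w(x))^2$.
By Claim a, $q_w$ is $N$-invariant, and so is $P_sq_w$. As $s$ grows, the
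maximum of $P_sq_w$ does not increase and the minimum does not decrease.
Their difference tends to $0$ by \eqref{eq:lip}, since $N$ has finitely many
orbits. So $P_sq_w$ converges uniformly to a constant $Q(w)$. If $w\neq0$,
then $Q(w)\geq\min P_1q_w>0$. Thus $Q$ is a positive definite quadratic
form. We choose $h$ orthonormal for $Q$.

Let $w=\langle v,h\rangle$. The sum in \eqref{eq:var} equals
$(w(x')-w(x))^2+\int_0^tP_sq_w(x')\,ds$, which proves \eqref{eq:var}. Next,
$P_sq_w-q_w=L\int_0^sP_uq_w\,du$. By \eqref{eq:folner}, the average of this
function over $W_j$ tends to $0$ for each fixed $s$. So the average of $q_w$
over $W_j$ tends to $Q(w)=|v|^2$. This average differs from the quotient in
\eqref{eq:energy} only by boundary terms, which tend to $0$. Claim b follows.

\medskip
Claim b says that the functions $\langle v,h\rangle$ give asymptotic
equality in Lemma \ref{l1}. Perturbing them determines how $m_x^t$ changes
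across an edge, as in the equality case of the Cram\'er-Rao inequality.

\medskip
\noindent{\bf Claim c:} As $t\to\infty$, uniformly over adjacent vertices
$x$ and $y$,
\begin{equation}\label{eq:score}
\sum_z\Bigl|m_y^t(z)-m_x^t(z)
\Bigl(1+\frac{\langle h(y)-h(x),h(z)-h(x)\rangle}t\Bigr)\Bigr|=o(t^{-1/2}).
\end{equation}

By Claim a, the left side depends only on the $N$-orbit of $(x,y)$. So we
may fix $x$ and $y$. It is enough to show that every sequence of times
tending to infinity has a subsequence along which \eqref{eq:score} holds.
Let $f_t(z)\in[-1,1]$ be the sign of the expression inside the absolute
value. Put
$$w_t=\sqrt t\,\bigl(P_tf_t-P_tf_t(x)\bigr),\qquad
c_t=\frac1{\sqrt t}\sum_zm_x^t(z)f_t(z)\bigl(h(z)-h(x)\bigr).$$
Then $\sqrt t$ times the left side of \eqref{eq:score} equals
\begin{equation}\label{eq:dual}
w_t(y)-\langle c_t,h(y)-h(x)\rangle .
\end{equation}
We have $w_t(x)=0$, and $\Lip(w_t)\leq\sqrt\Delta$ by \eqref{eq:lip}. The
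vectors $c_t$ are bounded by \eqref{eq:var}. Along a subsequence, therefore,
$w_t\to w$ pointwise and $c_t\to c$.

Apply \eqref{eq:lip} twice to $LP_tf_t=P_{t/2}LP_{t/2}f_t$, using
$\|Lg\|_\infty\leq\Lip(g)$. This gives $\Lip(Lw_t)\leq2\Delta/\sqrt t$. So
$Lw$ is constant, and the constant is $0$ by \eqref{eq:folner}. Hence
$w=\langle a,h-h(x)\rangle$ for some $a\in\R^\ell$. We show that $a=c$.

Fix $v\in\R^\ell$, and let $g_t=\langle v,h-h(x)\rangle/\sqrt t$. Apply
Lemma \ref{l1} to $g_t+f_t$ with $\rho={\bf 1}_{W_j}$. Since $P_th=h$, we get
\begin{equation}\label{eq:perturb}
2\,\cA\bigl({\bf 1}_{W_j},\langle v,h\rangle+w_t\bigr)
\leq\Delta\sum_{x'\in W_j}\bigl(P_t(g_t^2)(x')+2P_t(f_tg_t)(x')+1\bigr).
\end{equation}
By \eqref{eq:var}, $P_t(g_t^2)(x')\to|v|^2$. Also
$P_t(f_tg_t)(x)=\langle v,c_t\rangle$, and the Cauchy-Schwarz inequality and
\eqref{eq:tv} give
$$|P_t(f_tg_t)(x')-P_t(f_tg_t)(x)|^2
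\leq\|m_{x'}^t-m_x^t\|_1\bigl(P_t(g_t^2)(x')+P_t(g_t^2)(x)\bigr)\to0 .$$
In \eqref{eq:perturb}, first let $t\to\infty$ along the subsequence. Then
divide by $\Delta|W_j|$ and let $j\to\infty$. By \eqref{eq:energy},
$$|v+a|^2\leq|v|^2+2\langle v,c\rangle+1 .$$
Thus $2\langle v,a-c\rangle\leq1$ for every $v$, which forces $a=c$. So
\eqref{eq:dual} tends to $0$, and Claim c follows.

\medskip
Now suppose that $N_2o$ is infinite. Choose $p\in N_2o$ with
$n=d(o,p)\to\infty$, and put $t=(n/(8C_0))^2$. By \eqref{eq:diff}, each of
$m_o^t$ and $m_p^t$ gives mass at least $3/4$ to the vertices at distance
less than $n/2$ from its starting point. These two sets are disjoint, so
$\|m_o^t-m_p^t\|_1\geq1$.

Let $Z=\{z:|h(z)|^2\leq8(\ell+1)t\}$. By \eqref{eq:var},
$m_o^t(V\setminus Z)\leq1/8$ for large $t$. By Claim a, $h$ is invariant
under $N_2$. So $h(p)=h(o)=0$, and the same bound holds for $m_p^t$. Hence
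\begin{equation}\label{eq:far}
\sum_{z\in Z}|m_p^t(z)-m_o^t(z)|\geq\frac34 .
\end{equation}

Consider a geodesic $o=x_0,x_1,\ldots,x_n=p$. For $z\in Z$, define
$$F_i(z)=\exp\Bigl(\frac{|h(z)-h(x_i)|^2}{2t}\Bigr).$$
Since $h$ is Lipschitz and $n=8C_0\sqrt t$, we have
$|h(z)-h(x_i)|=O(\sqrt t)$, uniformly in $i$ and $z\in Z$. Therefore
$1\leq F_i(z)=O(1)$, and
$$\frac{F_i(z)}{F_{i+1}(z)}
=1+\frac{\langle h(x_{i+1})-h(x_i),h(z)-h(x_i)\rangle}t+O(1/t).$$
Claim c now gives, uniformly in $i$,
$$\sum_{z\in Z}\bigl|F_{i+1}(z)m_{x_{i+1}}^t(z)-F_i(z)m_{x_i}^t(z)\bigr|
=o(t^{-1/2}).$$
Add these $n$ estimates. Since $h(p)=h(o)$, we have $F_n=F_0\geq1$. Thus
$$\sum_{z\in Z}|m_p^t(z)-m_o^t(z)|\leq n\cdot o(t^{-1/2})=o(1).$$
This contradicts \eqref{eq:far}.

So $N_2o$ is finite. As the stabilizers in $N/K$ are finite, its commutator
subgroup $N_2/K$ is finite. A finitely generated group with finite
commutator subgroup has a center of finite index. Hence $N/K$ contains some
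$\Z^k$ with finite index. It acts properly and cocompactly on the quotient
graph $G/K$, which is quasi-isometric to $G$. By the \v{S}varc-Milnor lemma,
$G$ is quasi-isometric to $\Z^k$. In the case of a Cayley graph, $K$ is
trivial and $N$ has finite index in $\Gamma$, so $\Gamma$ is virtually
abelian. \hfill$\square$

\section{More on Cayley graphs}

The basic examples come from the criterion of Erbar and Maas for random
walks with commuting moves.

\medskip
\noindent{\bf Theorem (see \cite[Section 5]{EM})}
{\it Every Cayley graph of a finite abelian group has nonnegative entropic
curvature.}

\medskip
Each instance of \eqref{eq:def} involves only a finite ball. So nonnegative
entropic curvature passes to limits: if every ball of $G$ is isomorphic, as
a rooted graph, to a ball of the same radius in some graph with nonnegative
entropic curvature, then $G$ has nonnegative entropic curvature. Finitely
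generated abelian groups are residually finite. The theorem above therefore
extends to all of their Cayley graphs, including the root lattice graphs of
\cite{LLY}.

These examples show that Theorem \ref{t1} has the right form. For
$\Delta=2k$, the balls of $\Z^k$ grow like $r^{\Delta/2}$. The torus
$(\Z/m\Z)^k$ has $n=m^k$ vertices and spectral gap of order
$n^{-4/\Delta}/\Delta$. By a theorem of Alon and Roichman \cite{AR}, there
are abelian Cayley graphs on $n$ vertices that are expanders and have degree
$O(\log n)$.

In the other direction, Theorem \ref{t2} restricts finite groups as well. We
use the compactness argument that \cite{BHM} used for Ollivier's curvature.

\begin{corollary}\label{c1}
For every $\Delta$ there is a number $J(\Delta)$ with the following
property. If a finite or infinite group has a Cayley graph of degree
$\Delta$ with nonnegative entropic curvature, then it has an abelian
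subgroup of index at most $J(\Delta)$.
\end{corollary}
{\bf Proof:}
Suppose that such groups $\Gamma_n$ have no abelian subgroup of index at
most $n$. Label the generators of each by $1,\ldots,\Delta$. Pass to a
subsequence along which every word in the generators is either eventually
trivial or eventually nontrivial. The eventually trivial words define a
group $\Gamma$. Each ball in its Cayley graph agrees with the corresponding
ball for $\Gamma_n$ when $n$ is large. So this Cayley graph has nonnegative
entropic curvature.

By Theorem \ref{t2}, $\Gamma$ has an abelian subgroup of some finite index
$J$. In particular, $\Gamma$ is finitely presented. Its defining relations
hold in $\Gamma_n$ for large $n$. Then $\Gamma_n$ is a quotient of $\Gamma$
and has an abelian subgroup of index at most $J$. This is impossible for
$n\geq J$. \hfill$\square$

\medskip
Two questions remain. We do not know the best exponent in Item 1 of Theorem
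\ref{t1}, which lies between $\lfloor\Delta/2\rfloor$ and $5\Delta/4$. We
also do not know whether nonnegative entropic curvature implies volume
doubling at every vertex and every scale, as nonnegative Bakry-\'Emery
curvature does \cite{GHH}.

\end{document}
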